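# Bott vanishing and polyvector fields on homogeneous varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Buch, Thomsen, Lauritzen and Mehta: a flag variety satisfies Bott vanishing only if it is a product of projective spaces. The result holds in every characteristic and extends to non-reduced stabilizers. We also settle the Belmans–Smirnov conjecture on polyvector fields on generalised Grassmannians. It holds with exactly one family of exceptions, $\mathrm{OGr}(n-1,2n+1)$ for $n\ge4$.

## 1. Introduction

A smooth projective variety $X$ satisfies *Bott vanishing* if $H^q(X,\Omega^p_X\otimes\mathcal L)=0$ for all $q>0$, all $p$ and all ample $\mathcal L$. It is *Hochschild global* if $H^q(X,\Lambda^pT_X)=0$ for all $q>0$ and all $p$. For a Fano variety this is the case $\mathcal L=\omega_X^{-1}$ of Bott vanishing.

### Known results

In 1997 Buch, Thomsen, Lauritzen and Mehta [BTLM, Remark 2] conjectured that Bott vanishing fails for every flag variety $G/P$ that is not a product of projective spaces. We follow the formulation in [Be, Conjecture A]. The following cases have been treated:

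- Hermitian symmetric spaces and point–hyperplane incidence varieties ([BTLM], using Snow's work, e.g. [Sn]);
- full flag varieties (Paramasamy [P]);
- adjoint and coadjoint varieties (Belmans [Be]);
- the remaining isotropic Grassmannians, except $\mathrm{OGr}(n-1,2n+1)$ (Belmans–Smirnov [BS], Fonarev [F]).

The conjecture remained open even in Picard rank one. Achinger, Witaszek and Zdanowicz [AWZ] proved one of its consequences, that the Frobenius of such a variety does not lift modulo $p^2$.

A *generalised Grassmannian* is a complex variety $G/P$ with $G$ simple and $P$ maximal. The (co)minuscule and (co)adjoint ones are Hochschild global [BS, Theorem A]. Belmans and Smirnov conjectured that no others are [BS, Conjecture F], while warning that $\mathrm{OGr}(n-1,2n+1)$ might be an exception. Apart from this family and type $E_8$, they checked the conjecture by computer up to rank 10. Fonarev [F] proved it in the classical types outside this family. He asked whether the family is Hochschild global, which was open even for $\mathrm{OGr}(3,9)$.

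### New results

Call a variety *homogeneous* if a smooth connected algebraic group acts transitively on it.

**Theorem A.** *A projective homogeneous variety over an algebraically closed field satisfies Bott vanishing if and only if it is a product of an abelian variety and projective spaces (any factor may be a point).*

*If $X=G/P$ is a flag variety with $P$ reduced, and $X$ is not a product of projective spaces, then Bott vanishing fails already for $\mathcal O(1)$ or $\mathcal O(2)$. Here $\mathcal O(1)$ is the minimal ample line bundle.*

**Theorem B.** *A generalised Grassmannian is Hochschild global if and only if it is (co)minuscule, (co)adjoint, or $\mathrm{OGr}(n-1,2n+1)$.*

The new cases of Theorem B are the orthogonal family and seven varieties of type $E_8$. The proof also recovers the non-vanishing results of [F] and [BS], without a computer.

A smooth projective variety with an int-amplified endomorphism of degree invertible in the base field satisfies Bott vanishing [KT]. By Theorem A, a homogeneous variety with such an endomorphism is therefore a product of an abelian variety and projective spaces, in any characteristic.

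### Method

Mavlyutov [Ma] computed the cohomology of twisted forms on a simplicial toric variety in two steps. He took an acyclic resolution by residues along the strata, and then split it by torus characters. The piece attached to a character depends only on the face of the moment polytope that contains it.

Our argument on $G/P$ is analogous. Białynicki-Birula strata replace the torus orbits, and local cohomology replaces the residue complex. The weights on a face are then computed on a smaller flag variety, which reduces each non-vanishing statement to a short calculation. The vanishing in Theorem B also comes from passing to a face and building a resolution there. The weight estimate for local cohomology is modelled on Teleman's [Te], which Torres [To] applied to Bott vanishing on GIT quotients.

## 2. The face lemma

In this section the characteristic is arbitrary. Let $\mathbb G_m$ act on a smooth connected projective variety $X$. For a component $F$ of the fixed locus, put
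$$S_F=\{x:\lim_{t\to0}tx\in F\}.$$
By Białynicki-Birula's theory [BB], $S_F$ is smooth and the limit map $S_F\to F$ is affine. Along $F$, the normal bundle of $S_F$ is the negative-weight part of $T_X|_F$. One stratum $S_Y$ is open. It is reached from $X$ by removing the other strata one at a time, each closed in what remains.

Let $\nu_F$ be the sum of the negative weights of $T_X|_F$. Thus $\nu_F<0$ for $F\ne Y$. A subscript $a$ denotes the part of weight $a$.

**Lemma 1.** *Let $E$ be an equivariant vector bundle. Suppose that the weights of $E|_Y$ are at most $a$, and that for $F\ne Y$ the weights of $E|_F$ are less than $a-\nu_F$. Then for all $q$,*
$$H^q(X,E)_a\cong H^q\bigl(Y,(E|_Y)_a\bigr).$$

*Proof.* The direct image of $\mathcal O_{S_F}$ on $F$ has weights $\le0$, and its weight-zero part is $\mathcal O_F$. Suppose an equivariant bundle $E'$ on $S_F$ has weights $\le b$ along $F$. By graded Nakayama, its direct image has weights $\le b$, with weight-$b$ part $(E'|_F)_b$. In particular $H^q(S_Y,E)_a=H^q(Y,(E|_Y)_a)$.

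Now let $F\neq Y$, and let $N$ be the normal bundle of $S_F$. The only nonzero local cohomology sheaf of $E$ along $S_F$ is filtered by pole order, with quotients
$$E|_{S_F}\otimes\det N\otimes(\mathrm{Sym}^mN^*)^*,\qquad m\ge0.$$
These have weights $<a$ along $F$. Hence cohomology with supports in $S_F$ vanishes in weight $a$, and removing $S_F$ does not change $H^q(E)_a$. ∎

**Notation.** Let $G$ be semisimple, with maximal torus $T$, roots $\Phi$, simple roots $\Delta$, root vectors $e_\beta$ and Weyl group $W$. Let $U$ be the unipotent subgroup of positive roots. Let $X=G/P$, where the subgroup scheme $P$ contains the negative Borel subgroup, and let $o$ be the base point.

The *marked nodes* $I\subset\Delta$ are the simple roots that are not roots of $P_{\rm red}$. We write $(D,i)$ for the diagram $D$ with node $i$ marked, in Bourbaki's numbering. Let $\Psi$ be the set of positive roots whose support meets $I$.

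For $J\subset\Delta$, let $G_J$ be the Levi subgroup, with roots $\Phi_J$. We call $X_J=G_J\cdot o$ a *face* of $X$. It is homogeneous, with diagram $J$ and marked nodes $I\cap J$. Let $\mathbb G_m$ act through a cocharacter $\varphi$ that vanishes on $J$ and is positive on $\Delta\setminus J$. The dense orbit $Uo$ flows into $X_J$, which is closed, connected and pointwise fixed. So $X_J$ is the component $Y$ above.

For $\alpha\in I$, put $C_\alpha=X_{\{\alpha\}}$ and $D_\alpha=\overline{Us_\alpha o}$. The divisors $D_\alpha$ generate $\operatorname{Pic}X$, because their complement is an affine space. For $\alpha\ne\beta$, the divisor $D_\alpha$ and the curve $C_\beta$ are disjoint. Also $D_\alpha$ and $C_\alpha$ meet only at $s_\alpha o$, where they are the attracting and repelling cells of a regular dominant cocharacter. Hence $D_\alpha\cdot C_\beta=\delta_{\alpha\beta}$.

Pulling back to $G/P_{\rm red}$ shows that a line bundle is ample exactly when it has positive degree on each $C_\alpha$. We put $\mathcal O(1)=\mathcal O(\sum D_\alpha)$. The same description applies to $X_J$. So $\mathcal O(1)$ restricts to $\mathcal O(1)$, and every ample line bundle on $X_J$ extends to an ample one on $X$.

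**Corollary 2.** *If $\mathcal L$ is ample on $X$, then $H^q(X_J,\Omega^p_{X_J}\otimes\mathcal L)$ is a direct summand of $H^q(X,\Omega^p_X\otimes\mathcal L)$. In particular, Bott vanishing passes to faces.*

*Proof.* Linearize $\mathcal L$ for $\mathbb G_m$, and let $a$ be its weight on $Y=X_J$. Every $F\ne Y$ contains the limit at $t=\infty$ of a nonconstant orbit. By ampleness, $\mathcal L$ has larger weight at the other end of that orbit. So the maximal weight of $\mathcal L$ is attained only on $Y$.

The weights of $\Omega^p_X|_F$ are at most $-\nu_F$, and $(\Omega^p_X|_Y)_0=\Omega^p_Y$. Apply Lemma 1. ∎

## 3. Proof of Theorem A for reduced flag varieties

Let $X=G/P$ with $P$ reduced. The pair $(X,\mathcal O(1))$ has a smooth projective model over $\mathbb Z$, so by semicontinuity it suffices to prove the non-vanishing over $\mathbb C$.

Let $\lambda$ be the weight of $\mathcal O(1)$, the sum of the marked fundamental weights. The Atiyah–Bott formula expresses the equivariant Euler characteristics as a Hall–Littlewood polynomial:
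$$\sum_p(-t)^p\chi_T(X,\Omega^p(1))=\sum_{\mu\in W\lambda}e^\mu\prod_{\beta\in\Phi,\ (\mu,\beta)>0}\frac{1-te^{-\beta}}{1-e^{-\beta}}.\tag{1}$$
If some $t^pe^\eta$ with $p$ even has a negative coefficient, then $H^q(X,\Omega^p(1))\neq0$ for some odd $q$.

**Lemma 3.** *Suppose the diagram is a chain $\alpha_1,\dots,\alpha_r$ with $r\ge2$, possibly with a multiple bond, and $I=\{\alpha_1,\alpha_r\}$. Then $\Omega^2_X(1)$ has nonzero higher cohomology.*

*Proof.* Divide (1) by $e^\lambda$, expand in the variables $x_i=e^{-\alpha_i}$, and work modulo all $x_i^2$. A positive root $\beta$ gives the factor $1+(1-t)e^{-\beta}$. A negative root $\beta$ gives the factor $t+(t-1)e^{\beta}$. The positive roots with $e^{-\beta}\ne0$ are the sums over intervals of the chain. We compute the coefficient of $x_1\cdots x_r$.

Only weights $\mu=\lambda-\sum_{i\in K}\alpha_i$ with $K\subset\{1,\dots,r\}$ contribute. Every $\mu\in W\lambda$ is reached from $\lambda$ by simple reflections, each applied at a node where the current weight has positive pairing. Each step adds one negative root to the product in (1). For our $\mu$, each node of $K$ is used once, with pairing exactly 1.

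An unused node has positive pairing only if it is marked or adjacent to a used node. A last unused node has pairing at least 2. Hence the complement of $K$ is a nonempty interval, say of size $u=r-|K|$. The weight $\mu$ pairs positively with the ends of this interval and to zero with its interior.

The $|K|$ negative roots in the product have support meeting $K$, so together they contribute only $t^{|K|}$. The positive roots must partition the complementary interval into subintervals, each containing one of its ends. There is one such partition with one part, and there are $u-1$ with two parts. So $\mu$ contributes
$$t^{r-u}\bigl[(1-t)+(u-1)(1-t)^2\bigr].$$

Now take the coefficient of $t^2$. The set $K=\emptyset$ gives $r-1$. The sets $\{1\}$ and $\{r\}$ both occur, and each gives $3-2r$. At most three sets of size two occur, and each gives $r-2$. The total is at most
$$(r-1)+2(3-2r)+3(r-2)=-1.\qquad∎$$

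The cases in the next lemma are known to fail Bott vanishing [Sn, Be]. We give short proofs that also control the twist.

**Lemma 4.** *Let $X$ be a quadric of dimension at least 3, or have marked diagram $(G_2,2)$, $(C_3,2)$ or $(F_4,4)$. Then some $\Omega^p_X(m)$ with $m\in\{1,2\}$ has nonzero higher cohomology.*

*Proof.* **Quadrics.** On $Q^{2s-1}$ the bundle $\Omega^s(1)$ is irreducible, of highest weight $(1-s,1,\dots,1)$. On $Q^{2s-2}$ the bundle $\Omega^s(2)$ is irreducible, of highest weight $(2-s,1,\dots,1,0)$. By Borel–Weil–Bott they have nonzero $H^{s-1}$ and $H^{s-2}$ respectively.

**The case $(G_2,2)$.** Expand as in Lemma 3. Only $K=\emptyset$ and $K=\{2\}$ occur. The coefficient of $x_1x_2$ is $(1-t)+t(1-t)=1-t^2$.

**The cases $(C_3,2)$ and $(F_4,4)$.** Here $\lambda$ is the highest short root, and the only dominant weight below it is $0$. So (1) equals $c(t)+\sum_{\beta\text{ short}}e^\beta$ for a polynomial $c(t)$.

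Substitute $e^\beta\mapsto t^{-\operatorname{ht}\beta}$. If $\mu\ne\lambda$, the product in (1) involves a negative simple root and vanishes. For $\mu=\lambda$, the product becomes $\pi(t)=\sum_i b_{2i}(X)t^i$, by Macdonald's formula [Md]. Hence for $p>0$,
$$[t^p]\,c(t)=[t^{p+\operatorname{ht}\lambda}]\,\pi(t)-\#\{\text{short roots of height }p\}.$$

For $(C_3,2)$ we have $\operatorname{ht}\lambda=4$ and $\pi=(1+t^2)(1+t+\dots+t^5)$. Take $p=2$; the short roots of this height are $110$ and $011$.

For $(F_4,4)$ we have $\operatorname{ht}\lambda=8$ and $\pi=(1+t^4)(1+t+\dots+t^{11})$. Take $p=4$; the short roots of this height are $1111$ and $0121$.

In both cases $p$ is even and $[t^p]\,c(t)=1-2=-1$. ∎

By Corollary 2, it remains to show that if no face of $X$ occurs in Lemma 3 or 4, then $X$ is a product of projective spaces.

Let $D$ be a component of the diagram that contains a marked node. If it contained two, the chain joining two nearest ones would be a face as in Lemma 3. So it contains exactly one, $\alpha$. Also $D\ne G_2$, since $(G_2,1)$ is $Q^5$ and $(G_2,2)$ is excluded.

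If $\alpha$ had two neighbours, the three nodes would give $(A_3,2)=Q^4$, or $(B_3,2)\supset(B_2,1)=Q^3$, or $(C_3,2)$. So $\alpha$ is isolated or an end node. Walk from $\alpha$ to the first branch node or double bond.

- If there is none, $(D,\alpha)=(A_n,1)$.
- A branch node gives a face $(D_n,1)$, which is an excluded quadric.
- A double bond gives a face $(B_n,1)$, again an excluded quadric, or a face $(C_n,1)$.

In the last case, suppose $D$ continues beyond this $C_n$. Then either $n=2$ and there is a face $(B_3,3)=Q^6$, or $(D,\alpha)=(F_4,4)$. Both are excluded.

So every marked component is $(A_n,1)$ or $(C_n,1)$. These are projective spaces in every characteristic. This proves the conjecture of [BTLM] and the second assertion of Theorem A. ∎

## 4. Proof of Theorem A in general

We use two structure theorems.

- Every projective homogeneous variety is $A\times G/P$, where $A$ is an abelian variety and $P$ is a possibly non-reduced parabolic subgroup of a semisimple group $G$ (Sancho de Salas [SdS]).
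- A variety $G/P$ of Picard rank one is isomorphic to a flag variety with reduced stabilizer or, in characteristic 2, to a smooth hyperplane section of the Lagrangian Grassmannian $\mathrm{LG}(3,6)$ (Maccan [Mc1]; see also [Mc2, §5]).

Abelian varieties and projective spaces satisfy Bott vanishing. By Künneth, so does $A\times\prod\mathbb P^{n_i}$. Also by Künneth, Bott vanishing passes from $A\times G/P$ to $G/P$. So assume that $X=G/P$ satisfies Bott vanishing. We must show that it is a product of projective spaces.

**Step 1: Picard rank one.** By Section 3, we need only exclude a smooth hyperplane section $X$ of $Z=\mathrm{LG}(3,6)$. It lifts to characteristic zero. There $T_Z(-1)$ and $T_Z(-2)$ have no cohomology, since their highest weights plus $\rho$ are $(4,1,0)$ and $(3,0,-1)$. So $T_Z(-1)|_X$ has no cohomology, and the normal sequence gives
$$H^1(X,\Omega^4_X(2))=H^1(X,T_X(-1))\cong H^0(X,\mathcal O_X)\ne0.$$
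Semicontinuity gives the same non-vanishing in characteristic 2.

**Step 2: reductions.** Take $G=\prod G_j$ simply connected, with $G_j$ simple and $U=\prod U_j$. The projections $U\to U_j$ are limits of conjugations by $T$, so they preserve $U\cap P$. Hence $\prod G_jo\to X$ is an isomorphism over $Uo$, and therefore everywhere.

Each $G_jo$ is a face, so we may assume that $G$ is simple. Replace $G$ by its quotient by the scheme-theoretic kernel of the action. Then $\mathfrak g\to H^0(X,T_X)$ is injective. By Step 1 we may assume $|I|\ge2$. We show that $P$ is reduced, and Section 3 then finishes the proof.

**Step 3: normal bundles.** Fix $\alpha\in I$, and put $J=(\Delta\setminus I)\cup\{\alpha\}$ and $Y=X_J$. By Corollary 2 and Step 1, $Y\cong\mathbb P^s$ with $s\geq1$. We claim that $N_{Y/X}$ has no subbundle of positive degree.

Otherwise the preimage of such a subbundle in $T_X|_Y$ has degree at least $s+2$. If this preimage has rank $p$, we get a surjection
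$$\Omega^p_X(1)\to\mathcal O_Y(-d),\qquad d\ge s+1.$$
The bundle $\mathcal M=\mathcal O(\sum_{\beta\ne\alpha}D_\beta)$ is globally generated, by homogeneity. The morphism $f$ that it defines contracts $Y$ and has $s$-dimensional fibres, as one sees on $G/P_{\rm red}$. Therefore $R^sf_*$ is right exact, and $R^sf_*\Omega^p_X(1)\ne0$. It follows that $H^s(X,\Omega^p_X(1)\otimes\mathcal M^m)\ne0$ for $m\gg0$. This contradiction proves the claim.

The image of $\mathfrak g\otimes\mathcal O_Y\to N_{Y/X}$ is a subbundle, by $G_J$-equivariance. It is globally generated and has degree $\le0$, so it is trivial. Thus a vector field from $\mathfrak g$ that is tangent to $Y$ at $o$ is tangent to $Y$ everywhere. The space of these fields is therefore $G_J$-stable.

Put $\Sigma=\{\beta\in\Psi:e_\beta(o)=0\}$. For $\beta\in\Phi^+\setminus\Phi_J$, the vector $e_\beta(o)$ has positive $\varphi$-weight, so it is tangent to $Y$ only if it is zero. We conclude that
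$$\Sigma\setminus\Phi_J\ \text{ is stable under the Weyl group of }G_J.\tag{2}$$

**Step 4: $\Sigma$ is empty.** Let $\beta\in\Psi$ be non-dominant. Choose a simple root $\gamma$ with $(\beta,\gamma)<0$. If the support of $\beta$ is not all of $\Delta$, choose $\gamma$ outside it.

Since $|I|\ge2$, we can choose $\alpha$ in Step 3 so that $\gamma\in J$ and $\beta\notin\Phi_J$. Indeed, if $\gamma\in I$, take $\alpha=\gamma$. Otherwise take $\alpha$ different from some marked node in the support of $\beta$. By (2), $\beta\in\Sigma$ if and only if $s_\gamma\beta\in\Sigma$. Iterating, a root of $\Psi$ lies in $\Sigma$ if and only if the dominant root of the same length does.

A nonzero $U$-invariant vector field cannot vanish at $o$, because $Uo$ is dense. So the highest root is not in $\Sigma$, and hence no long root is.

Suppose there are two root lengths and the highest short root $\theta$ lies in $\Sigma$. Then $\operatorname{Lie}P$ contains every short root vector. Moreover $e_\theta$ is not $U$-invariant, so the root subgroup of some $\delta>0$ moves it. Since $(\theta,\delta)\ge0$, the vectors $\theta+j\delta$ with $j\geq2$ are too long to be roots. Therefore $[e_\delta,e_\theta]\ne0$. The root $\theta+\delta$ is longer than both $\theta$ and $\delta$, so it is long and $\delta$ is short. Then $[e_\delta,e_\theta]\in\operatorname{Lie}P$ puts a long root in $\Sigma$, a contradiction.

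Thus $\Sigma=\emptyset$. Hence $\operatorname{Lie}P=\operatorname{Lie}P_{\rm red}$, and $P$ is reduced. ∎

## 5. Theorem B: non-vanishing

From now on the field is $\mathbb C$ and $I=\{\alpha\}$. Take a face $Y=X_J$ with $\alpha\in J$, and grade $\mathfrak g=\bigoplus\mathfrak g_i$ by $\varphi$. Let $c$ be the largest weight of $\varphi$ on $\mathfrak p$. Let $\mathcal K\subset\mathfrak g_c\otimes\mathcal O_Y$ be the homogeneous subbundle with fibre $\mathfrak p\cap\mathfrak g_c$ at $o$.

**Proposition 5.** *Suppose that $\mathrm{Sym}^i\mathcal K$ has no higher cohomology for $i<j$, and that $H^q(Y,\mathrm{Sym}^j\mathcal K)\ne0$ for some $q>j$. Then*
$$H^{q-j}(X,\Lambda^pT_X)\ne0\qquad\text{for }p=j+\dim\mathfrak g_{>c}.$$

*Proof.* Put $\mathcal Q=(\mathfrak g_c\otimes\mathcal O_Y)/\mathcal K$. The Koszul resolution
$$0\to\mathrm{Sym}^j\mathcal K\to\mathrm{Sym}^{j-1}\mathcal K\otimes\mathfrak g_c\to\dots\to\Lambda^j\mathfrak g_c\otimes\mathcal O_Y\to\Lambda^j\mathcal Q\to0$$
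gives $H^{q-j}(Y,\Lambda^j\mathcal Q)\cong H^q(Y,\mathrm{Sym}^j\mathcal K)\ne0$. In particular $j\le\dim\mathfrak g_c$.

The largest weight of $\Lambda^p\mathfrak g$ is therefore $a=cj+\sum_{i>c}i\dim\mathfrak g_i$. Since $\Lambda^pT_X$ is a quotient of $\Lambda^p\mathfrak g\otimes\mathcal O_X$, its weights are at most $a$ at every fixed point. So Lemma 1 applies.

The weight-$i$ part of $T_X|_Y$ is $\mathfrak g_i\otimes\mathcal O_Y$ for $i>c$, and it is $\mathcal Q$ for $i=c$. Hence $(\Lambda^pT_X|_Y)_a=\det\mathfrak g_{>c}\otimes\Lambda^j\mathcal Q$, and the result follows. ∎

Choose a component $C$ of $\Delta\setminus\{\alpha\}$, with highest root $\xi$. Obtain $J$ from $\Delta$ by deleting the nodes of $C$ that are not orthogonal to $\xi$. Every other root of $C$ lies below $\xi$ by at least one deleted node, and the other components have $\varphi$-weight zero. So $\mathfrak p\cap\mathfrak g_c=\mathbb Ce_\xi$, and
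$$\mathcal K=\mathcal O_Y(-b),\qquad b=-\langle\xi,\alpha^\vee\rangle>0.$$

Write $\omega_Y=\mathcal O(-\iota)$. Proposition 5 applies with $j=\lceil\iota/b\rceil$ and $q=\dim Y$, provided that $j<\dim Y$. This holds in every row of the following table. Here $\mathbb S_m$ is the spinor variety of $D_m$. We have $b=2$ in the first row and $b=1$ in all others.

| $X$ | $C$ | $Y$ | $\dim Y$ | $j$ |
|---|---|---|---|---|
| $(C_n,k)$, $3\le k\le n-1$ | contains $n$ | $\mathbb P^k$ | $k$ | $\lfloor k/2\rfloor+1$ |
| $(B_n,k)$, $(D_n,k)$, $3\le k\le n-2$ | contains $n$ | $\mathrm{Gr}(k,k+2)$ | $2k$ | $k+2$ |
| $(E_8,1)$ | $\{2,\dots,8\}$ | $(E_6,1)$ | 16 | 12 |
| $(E_n,2)$, $n=7,8$ | $\{1,3,\dots,n\}$ | $\mathbb S_{n-2}$ | 10, 15 | 8, 10 |
| $(E_n,3)$, $n=6,7,8$ | $\{1\}$ | $\mathbb S_{n-1}$ | 10, 15, 21 | 8, 10, 12 |
| $(E_n,4)$, $n=6,7,8$ | $\{2\}$ | $\mathrm{Gr}(3,n)$ | $3n-9$ | $n$ |
| $(E_n,5)$, $n=6,7,8$ | $\{6,\dots,n\}$ | $\mathbb S_5$ | 10 | 8 |
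| $(E_n,6)$, $n=7,8$ | $\{7,\dots,n\}$ | $(E_6,6)$ | 16 | 12 |
| $(E_8,7)$ | $\{8\}$ | $(E_7,7)$ | 27 | 18 |
| $(F_4,2)$ | $\{1\}$ | $\mathrm{LG}(3,6)$ | 6 | 4 |

For $(F_4,3)$, take $J=\{2,3,4\}$ instead, so that $Y=(C_3,2)$. The bundle $\mathcal K$ is irreducible of rank two, with weights $\alpha_1$ and $\alpha_1+\alpha_2$. In the $C_3$ coordinates $\alpha_4=\varepsilon_1-\varepsilon_2$, $\alpha_3=\varepsilon_2-\varepsilon_3$, $\alpha_2=2\varepsilon_3$, its highest weight is $(-1,-1,1)$.

Thus $\mathrm{Sym}^i\mathcal K$ is irreducible, and its highest weight plus $\rho$ is $(3-i,2-i,1+i)$. This is singular for $i=1,2,3$. For $i=4$ it is $(-1,-2,5)$, which is regular and negative on exactly five positive roots. Proposition 5 applies with $j=4$ and $q=5$.

Apart from $(B_n,n-1)$, these cases exhaust the generalised Grassmannians that are neither (co)minuscule nor (co)adjoint.

## 6. Theorem B: vanishing

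In view of [BS, Theorem A], it remains to prove the following.

**Theorem 6.** *Let $X=\mathrm{OGr}(n-1,2n+1)$. Then $H^q(X,\Lambda^pT_X\otimes\mathcal O(m))=0$ for all $q>0$, $p\ge0$ and $m\ge0$.*

Here $G=\mathrm{SO}_{2n+1}$, and $P$ has Levi factor $L=\mathrm{GL}_{n-1}\times\mathrm{SO}_3$. Let $\mathfrak u$ be the nilradical of $\mathfrak p$. We use the face
$$Y=G'/P'\cong\mathbb P^{n-1},\qquad G'=\mathrm{GL}_n,\quad P'=P\cap G'.$$
The Levi factor of $P'$ is $L'=\mathrm{GL}_{n-1}\times\mathrm{GL}_1$. Its nilradical $\mathfrak u'$ has roots $\varepsilon_n-\varepsilon_i$ for $i<n$. We use the same symbol for a module and its homogeneous bundle.

Let $e=e_{\varepsilon_n}$ be the raising operator of $\mathfrak{so}_3$. It commutes with $\mathfrak u'$ and with $\mathrm{GL}_{n-1}$. So for a $P$-module $E$, the kernel $E^+$ of $e$ is a $P'$-module. The functor $E\mapsto E^+$ is exact, since $\mathrm{SO}_3$ is reductive.

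Call a module *polynomial* if the first $n-1$ coordinates of each of its weights are nonnegative. Call the last coordinate of a weight its *level*.

**Lemma 7.** *Let $E$ be a finite-dimensional polynomial $P$-module. If $H^q(Y,E^+)=0$, then $H^q(X,E)=0$.*

*Proof.* Let $V$ be an irreducible $G$-module of highest weight $\mu$. Let $V'\subset V$ be the $G'$-submodule generated by the highest weight vector. It is killed by $e$. By Bott [Bo], the multiplicities of $V$ in $H^\bullet(X,E)$ and of $V'$ in $H^\bullet(Y,E^+)$ are computed by the Lie algebra cochain complexes
$$\operatorname{Hom}_L(\Lambda^\bullet\mathfrak u\otimes V,E)\qquad\text{and}\qquad\operatorname{Hom}_{L'}(\Lambda^\bullet\mathfrak u'\otimes V',E^+).$$
Since $e$ kills $\Lambda^\bullet\mathfrak u'\otimes V'$, restriction is a chain map from the first complex to the second. We show that it is a quasi-isomorphism.

Both complexes are exact functors of $E$. So we may assume that $E$ is irreducible, of highest weight $\eta$. Then $\mathfrak u$ acts trivially on $E$, and $E^+$ is the irreducible $L'$-module of highest weight $\eta$. The map on cohomology is
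$$\operatorname{Hom}_L(H_q(\mathfrak u,V),E)\to\operatorname{Hom}_{L'}(H_q(\mathfrak u',V'),E^+).\tag{3}$$

By Kostant's theorem [Ko], the source of (3) vanishes unless $\eta+\rho=w(\mu+\rho)$ for some $w\in W$ of length $q$. In that case it is one-dimensional, and the relevant highest weight vector in homology is represented by
$$\Bigl(\bigwedge_{\beta\in\Phi^+\cap w\Phi^-}e_{-\beta}\Bigr)\otimes v_{w\mu},$$
where $v_{w\mu}$ is an extremal weight vector. The same statement holds for the target, with $w$ restricted to the symmetric group $S_n$.

All coordinates of $\eta$ are nonnegative: the first $n-1$ by hypothesis, and the last by $L$-dominance. Hence $\eta+\rho=w(\mu+\rho)$ forces $w\in S_n$. So either both sides of (3) vanish, or both are one-dimensional and their highest weight vectors are represented by the same chain. In each case (3) is an isomorphism. ∎

*Proof of Theorem 6.* The $P'$-module $\mathfrak g/\mathfrak p$ is the sum of two submodules.

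- The submodule $\mathfrak a=\mathbb C^{n-1}\otimes\mathbb C^3$ has weights $\varepsilon_i+\varepsilon_n$, $\varepsilon_i$, $\varepsilon_i-\varepsilon_n$ for $i<n$. It is $L$-stable, and $\mathfrak u$ acts trivially on it.
- The submodule $\mathfrak b$ has weights $\varepsilon_i+\varepsilon_j$ for $i<j\le n$. It is killed by $e$, and it is the restriction of the $G'$-module $\Lambda^2\mathbb C^n$.

Their intersection $\mathfrak r$ has weights $\varepsilon_i+\varepsilon_n$, all of level 1. Let $A$, $B$, $R$ be the exterior algebras of $\mathfrak a$, $\mathfrak b$, $\mathfrak r$. Both $A$ and $B$ are free over $R$, and $\Lambda^\bullet(\mathfrak g/\mathfrak p)=B\otimes_RA$. The operator $e$ is a derivation that kills $B$, so
$$\bigl(\Lambda^\bullet(\mathfrak g/\mathfrak p)\bigr)^+=B\otimes_RM,\qquad M=A^+.$$

**Claim.** *The levels of $N_i=\operatorname{Tor}^R_i(\mathbb C,M)$ are at most $i+1$.*

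Let $A'$ be $A$ with all levels lowered by one. We have an exact sequence of $R$-modules with level-preserving maps
$$0\to M\to A\xrightarrow{\ e\ }A'\to C\to0.$$
By $\mathfrak{sl}_2$-theory, every vector of positive level in $A$ lies in the image of $e$. So $C$ has levels $\le-1$.

The residue field of an exterior algebra has a linear resolution, so $\operatorname{Tor}^R_i(\mathbb C,\mathbb C)$ is concentrated in level $i$. Filtering $C$ by copies of $\mathbb C$, we see that $\operatorname{Tor}^R_i(\mathbb C,C)$ has levels $\le i-1$.

For $i\ge1$ we have $N_i\cong\operatorname{Tor}^R_{i+2}(\mathbb C,C)$, which gives the claim. For $i=0$ there is an exact sequence
$$\operatorname{Tor}^R_2(\mathbb C,C)\to N_0\to\mathbb C\otimes_RA=\Lambda^\bullet(\mathfrak a/\mathfrak r).$$
Its outer terms have levels $\le1$ and $\le0$. This proves the claim.

Since $L'$ is reductive, $M$ has an $L'$-equivariant minimal free resolution, with terms $R\otimes N_i$. Each $N_i$ is polynomial, because $N_0$ is a quotient of $M$ and $N_{i+1}$ is a subquotient of $R\otimes N_i$.

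The algebra $\mathfrak u'$ acts trivially on $R$ and $M$. Letting it act trivially on each $N_i$ therefore makes the resolution $P'$-equivariant. Apply $B\otimes_R-$, and twist by the character $\det^m$ of $\mathrm{GL}_{n-1}$. Writing $E=\Lambda^\bullet(\mathfrak g/\mathfrak p)\otimes\det^m$, we obtain an exact sequence of bundles on $Y$:
$$\dots\to B\otimes N_1\otimes{\det}^m\to B\otimes N_0\otimes{\det}^m\to E^+\to0.\tag{4}$$
The bundle $B$ is trivial, since it comes from a $G'$-module.

Let $(\kappa_1,\dots,\kappa_{n-1};\ell)$ be the highest weight of an irreducible summand of $N_i\otimes\det^m$. Then $\kappa_1\ge\dots\ge\kappa_{n-1}\ge0$ and $\ell\le i+1$. By Borel–Weil–Bott, its cohomology on $Y$ can occur only in the degree equal to the number of inversions of
$$(\kappa_1+n-1,\ \dots,\ \kappa_{n-1}+1,\ \ell).$$
The first $n-1$ entries are strictly decreasing positive integers, so at most $i$ of them are smaller than $\ell$. Hence the $i$-th term of (4) has no cohomology in degrees above $i$.

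Let $Z_i$ be the $i$-th syzygy of (4), with $Z_0=E^+$. For $q>0$ we get injections
$$H^q(Y,Z_0)\hookrightarrow H^{q+1}(Y,Z_1)\hookrightarrow H^{q+2}(Y,Z_2)\hookrightarrow\cdots.$$
These groups vanish once the degree exceeds $\dim Y$. So $H^q(Y,E^+)=0$, and Lemma 7 gives $H^q(X,E)=0$. This proves Theorem 6 and completes the proof of Theorem B. ∎
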